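\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\ee}{\mathsf e}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathsf{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\title{Lipschitz extension beyond the square root of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct $n$-dimensional normed spaces in which extending a Banach-valued Lipschitz function from a subset can multiply its Lipschitz constant by $n^{16/31-o(1)}$. Thus the largest Lipschitz extension modulus in dimension $n$ is not of order $\sqrt n$, which was the best known lower bound. One ingredient is a dimension reduction theorem for graph metrics, in which the target is a normed space modulo a lattice.
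\end{abstract}

\section{Introduction}

For a mapping $f$ between metric spaces, let $\|f\|_\Lip$ be its Lipschitz constant. The \emph{Lipschitz extension modulus} $\ee(X)$ of a metric space $X$ is the infimum of those $K\ge1$ with the following property: for every $S\subseteq X$ and every Banach space $Z$, each Lipschitz map $f:S\to Z$ has an extension $F:X\to Z$ with $\|F\|_\Lip\le K\|f\|_\Lip$. The notation $A\lesssim B$ stands for $A\le CB$ with $C$ a universal constant.

Johnson, Lindenstrauss and Schechtman \cite{JLS86} proved in 1986 that $\ee(X)\lesssim n$ for every $n$-dimensional normed space $X$. In the other direction, Lindenstrauss \cite{Lin64} showed that a Lipschitz retraction onto a subspace of $X$ can be replaced by a linear projection without increasing its constant. Badly complemented subspaces therefore give examples with $\ee(X)\gtrsim\sqrt n$. This argument can give no more, because by the Kadec--Snobar theorem \cite{KS71} every subspace of $X$ is the range of a projection of norm at most $\sqrt n$.

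Other obstructions are known. Nets were used in \cite{JLS86}, and by Mendel and Naor \cite{MN13}, who built on a construction of Kalton \cite{Kal04} to prove that $\ee(\ell_2^n)\gtrsim n^{1/4}$. Lee and Naor \cite{LN05} proved that $\ee(\ell_2^n)\lesssim\sqrt n$, and Naor \cite{Nao24} proved that $\ee(\ell_\infty^n)$ is of order exactly $\sqrt n$. For extension from an $N$-point subset of an arbitrary metric space, Naor and Rabani \cite{NR17} obtained the lower bound $\sqrt{\log N}$. The square root has been exceeded for the related $0$-extension problem by Schwartz and Tur \cite{ST21}, but there the extension is required to take its values in $S$ itself. None of these results gives a normed space whose modulus has larger order than $\sqrt n$. The largest possible growth rate of $\ee(X)$ is a longstanding open question (see \cite{Nao21,Nao24}), and in particular it was not known whether $\ee(X)\lesssim\sqrt{\dim X}$ always holds. Our main result is that it does not.

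\begin{theorem}\label{thm:main}
For every $n\ge2$ there is an $n$-dimensional normed space $X$ with
$$
\ee(X)\gtrsim\frac{n^{16/31}}{(\log n)^3}.
$$
\end{theorem}

So the Kadec--Snobar bound fails for Lipschitz extension, by a power of the dimension. We do not determine the optimal exponent, which now lies in $[16/31,1]$.

\subsection{Tori and lamps}

The set from which we extend is periodic, and this allows us to work in a quotient $X/\Lambda$ by a discrete subgroup, with the metric $\dist(x+\Lambda,y+\Lambda)=\min_{p\in\Lambda}\|x-y+p\|$. Such quotients are much more flexible than normed spaces. (For Euclidean norms, Khot and Naor \cite{KN06} showed that they can be far from any subset of Hilbert space.) Below, $d_H$ is the shortest path distance in a graph $H$, equal to $\infty$ between different components.

\begin{theorem}\label{thm:torus}
Let $H=(V,E)$ be a finite graph with at least one edge, and let $T\ge1$. There are an integer $N\lesssim T^2\log|V|$, a norm on $\R^N$, and a map $\f:V\to\R^N/2\Z^N$ such that for all $a,b\in V$,
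$$
\tfrac12\min\{d_H(a,b),T\}\le\dist(\f(a),\f(b))\le d_H(a,b).
$$
\end{theorem}

Without the lattice this would be false: Matou\v{s}ek \cite{Mat96} showed that graph metrics truncated at a suitable constant can require dimension polynomial in $|V|$.

We now describe the example informally. Its points carry a vector $\xi\in\R^n$, a configuration of lamps $z\in\{-1,1\}^n$ that is correlated with $\xi$, and the position $u$ of a lamplighter in a graph $\Gamma$. The lamps come in blocks, and $u$ determines which blocks are open, meaning that their lamps are cheap to switch. An extension assigns to each point a signed measure on a separated set of similar triples $(u',z',\xi')$. Since $\xi'$ has to stay close to $\xi$, the lamps $z'$ have to be correlated with $\xi$. There are two ways to arrange this. The first is to copy $z$. This is expensive in open blocks, and hence in all blocks, because any one block can be opened quickly. The second is to let $z'$ respond to changes of $\xi$. Then many blocks have to change together, and $\Gamma$ is built so that opening many blocks takes a long walk. Theorem~\ref{thm:torus} makes the length of that walk visible to a norm.

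Section~\ref{sec:tori} deals with quotients by lattices, Section~\ref{sec:graph} constructs $\Gamma$, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

\subsection{Open problems}

\noindent{\bf Problem 1.} Are there $n$-dimensional normed spaces with $\ee(X)=n^{1-o(1)}$? We see no reason for the exponent $16/31$ to be optimal.

\medskip
\noindent{\bf Problem 2.} Our norm is random. Does Theorem~\ref{thm:main} hold, with some exponent larger than $1/2$, for $X=\ell_1^n$?

\medskip
\noindent{\bf Problem 3.} Is $\ee(\ell_2^n)\gtrsim n^{1/4+c}$ for some $c>0$?

\section{Normed spaces modulo lattices}\label{sec:tori}

Here we prove Theorem~\ref{thm:torus}, and check that extensions descend to quotients.

\subsection{Embedding graphs into tori}

The norm is given by a random polytope, in the manner of Gluskin \cite{Glu81}.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
For $1\le i\le N$ choose $\f_i:V\to\{0,1\}$ and $s_i:E\to\{-1,1\}$ uniformly and independently. Put $\f=(\f_1,\dots,\f_N)$. For an edge $e=\{a,b\}$ define $v_e\in\R^N$ by $v_e(i)=s_i(e)|\f_i(a)-\f_i(b)|$, and set
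$$
\|x\|=\min\Big\{\|c\|_1+\|y\|_1:\ c\in\R^E,\ y\in\R^N,\ x=\sum_{e}c_ev_e+y\Big\}.
$$
Since $\f(a)-\f(b)\in v_e+2\Z^N$ when $e=\{a,b\}$, the upper bound holds. For the lower bound, given any $a,b\in V$ and $c\in\R^E$, let
$$
Q_{ab}(c)=\frac1N\sum_{i=1}^N\cos\Big(\pi\Big(\f_i(a)-\f_i(b)-\sum_ec_ev_e(i)\Big)\Big).
$$

\begin{claim}\label{cl:mean}
If $\|c\|_1<\frac12d_H(a,b)$ then $\E\,Q_{ab}(c)\le\frac12$.
\end{claim}
\begin{proof}
Given $\f_i$, the mean of the $i$th summand is $(-1)^{\f_i(a)+\f_i(b)}\prod_e\cos(\pi c_e)$, where the product is over the edges cut by $\f_i$. Let $O=\{e:\cos(\pi c_e)<0\}$, and let $\partial O$ be the set of vertices of odd degree in $O$. We have $|O|\le2\|c\|_1<d_H(a,b)$, so $O$ contains no path from $a$ to $b$. Hence $W=\partial O\,\triangle\,\{a,b\}$ is nonempty. The conditional mean equals $\prod_{x\in W}(-1)^{\f_i(x)}$ times a number in $[0,1]$. It is therefore nonpositive with probability at least $\frac12$.
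\end{proof}

Let $Z_{ab}=\sup_{\|c\|_1\le T}(Q_{ab}(c)-\E\,Q_{ab}(c))$. We use symmetrization and the contraction principle \cite{LT91,BLM13}. The latter says that applying a $\pi$-Lipschitz function in each coordinate multiplies the expected supremum of a Rademacher process by at most $\pi$. With independent signs $\e_i$, this gives
$$
\E Z_{ab}\le\frac{2\pi T}{N}\,\E\max_{e\in E}\Big|\sum_{i=1}^N\e_iv_e(i)\Big|\le2\pi T\sqrt{\frac{2\log(2|E|)}{N}}.
$$
Changing one pair $(\f_i,s_i)$ changes $Z_{ab}$ by at most $2/N$, so $\Pr[Z_{ab}>\E Z_{ab}+\frac18]\le e^{-N/128}$ by the bounded differences inequality. Take $N=\lceil CT^2\log|V|\rceil$ with $C$ large. Then $\pi T/N<\frac14$, and we can fix an outcome in which $Z_{ab}\le\frac14$ for all $a,b$.

Suppose that $\dist(\f(a),\f(b))<\frac12\min\{d_H(a,b),T\}$. Then $\f(a)-\f(b)-\sum_ec_ev_e\in y+2\Z^N$ for some $c,y$ with $\|c\|_1+\|y\|_1<\frac12\min\{d_H(a,b),T\}$. Thus $Q_{ab}(c)\ge1-\pi\|y\|_1/N>\frac34$, whereas Claim~\ref{cl:mean} gives $Q_{ab}(c)\le\frac34$.
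\end{proof}

\subsection{Periodic extensions}

The next lemma combines the usual linearization of the extension problem with averaging.

\begin{lemma}\label{lem:average}
Let $X$ be a finite-dimensional normed space, $\Lambda\subseteq X$ a discrete subgroup, $S\subseteq X/\Lambda$ a nonempty finite set, and $K>\ee(X)$. There are linear functionals $\{\mu_x\}_{x\in X/\Lambda}$ on $\R^S$ such that $\mu_s(g)=g(s)$ for $s\in S$, and
\begin{equation}\label{eq:mu}
|\mu_x(g)-\mu_y(g)|\le K\,\dist(x,y)\,\|g\|_\Lip\qquad(x,y\in X/\Lambda,\ g\in\R^S).
\end{equation}
\end{lemma}
\begin{proof}
Let $Z$ be the space of functionals on $\R^S$ that vanish on constants, with the norm dual to $\|\cdot\|_\Lip$. Fix $s_0\in S$. On the preimage of $S$ in $X$, the map $f(x)=\delta_{x+\Lambda}-\delta_{s_0}\in Z$ is $1$-Lipschitz. Let $F$ be a $K$-Lipschitz extension of $f$. As $f$ is periodic, $F$ is bounded on each coset of $\Lambda$. Average the translates of $F$ over larger and larger boxes in $\Lambda$. The averages are $K$-Lipschitz extensions of $f$, so a subsequence converges locally uniformly to some $F_\infty$. Boundedness on cosets implies that $F_\infty$ is periodic. Take $\mu_{x+\Lambda}=F_\infty(x)+\delta_{s_0}$.
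\end{proof}

\section{The graph of the lamplighter}\label{sec:graph}

For the rest of the paper $q$ is a sufficiently large power of $2$, and
$$
\lambda=\log q,\qquad r=q^4,\qquad m=r^3,\qquad B=q^{19},\qquad\eta=10^{-6}.
$$
We write $[m]=\{1,\dots,m\}$ and $t_+=\max\{t,0\}$. The elements of $[m]$ are called \emph{blocks}. In the following proposition, $A(u)$ is the set of blocks that are \emph{open} at $u$. Part (i) expresses that one block can be opened in about $\sqrt r$ steps. Part (ii) provides, on each large ball of the pseudometric induced by $b$, slowly varying weights that avoid the open blocks.

\begin{proposition}\label{prop:graph}
There are a finite $r$-regular graph $\Gamma=(V,E)$, a map $b:V\to\ell_1^M$, and sets $A(u)\subseteq[m]$ for $u\in V$, such that $M+\log|V|\lesssim B\lambda$, every edge $uu'$ satisfies $\|b(u)-b(u')\|_1\le1$, and the following hold.
\begin{enumerate}
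\item[(i)] For every $v\in[m]$ and $\Phi:V\to\R$, averaging over uniform vertices and edges,
$$
\E_u\Phi(u)\le\max_{u:\,v\in A(u)}\Phi(u)+O(\sqrt r)\,\E_{uu'\in E}|\Phi(u)-\Phi(u')|.
$$
\item[(ii)] For every $c\in V$ there are $\chi_0,\chi_1:V\to[0,1]$ and $\omega^0,\omega^1:V\to[0,1]^m$ with
$$
\chi_0(u)+\chi_1(u)=\big(1-\|b(u)-b(c)\|_1/B\big)_+,
$$
such that each of the two pairs $(\chi,\omega)=(\chi_a,\omega^a)$ satisfies:
\begin{enumerate}
\item[(a)] $\omega_v(u)=0$ whenever $v\in A(u)$;
\item[(b)] $\sum_v(1-\omega_v(u))\le\eta m$ whenever $\chi(u)>0$;
\item[(c)] on every edge, $|\chi(u)-\chi(u')|\lesssim\lambda/r$, and if $\chi(u)\chi(u')>0$ then $\|\omega(u)-\omega(u')\|_1\lesssim\sqrt r$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\subsection{A cover of the cube}

We pass to a $\Z_2^M$-cover of a graph of large girth. This is a small random substitute for the $\Z_2$-homology covers used by Arzhantseva, Guentner and \v{S}pakula \cite{AGS12}.

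\begin{lemma}\label{lem:cover}
There are a finite $r$-regular graph $\Gamma=(V,E)$ and maps $w:V\to\{-1,1\}^r$ and $b:V\to\ell_1^M$, with $M+\log|V|\lesssim B\lambda$, that have the following properties. All fibers of $w$ have the same size, and $w$ maps the neighbors of each $u$ bijectively onto the neighbors of $w(u)$ in the cube. Along an edge, $b$ moves by at most $1$. For every $c\in V$, the set $\{u:\|b(u)-b(c)\|_1\le B+1\}$ induces a forest.
\end{lemma}
\begin{proof}
Put $j=8B$, $t=3\log_2r$ and $M=256tj$. By the theorem of Erd\H{o}s and Sachs \cite{ES63}, followed by a double cover, there is a bipartite $r$-regular graph $G$ of girth greater than $j$ with at most $r^{j+1}$ vertices. Fix a proper coloring of its edges by $[r]$. Label each edge independently by a sum of $t$ independent, uniformly chosen standard basis vectors of $\Z_2^M$.

A path with $j$ edges involves $tj$ basis vectors. Each repeats an earlier one with conditional probability at most $1/256$. So the probability of at least $tj/4$ repeats is at most $2^{tj}256^{-tj/4}=r^{-3j}$. There are at most $r^{2j+1}$ such paths, and we fix labels for which all of them have fewer than $tj/4$ repeats. The sum of the labels on any such path then has Hamming weight greater than $tj/2=4Bt$.

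Let $V=V(G)\times\Z_2^M\times\{-1,1\}^r$. An edge of $\Gamma$ crosses an edge $e$ of $G$, adds the label of $e$ to the second component, and flips the coordinate of the third component given by the color of $e$. Let $w$ be the third component. Let $b$ be $1/t$ times the second component, viewed in $\{0,1\}^M$. Only the last assertion needs proof. A cycle in $\Gamma$ projects to a closed non-backtracking walk in $G$. It thus has more than $j$ edges, and its first $j$ edges project to a path. Hence it contains two vertices whose images under $b$ are more than $4B\ge2(B+1)$ apart.
\end{proof}

\subsection{Open blocks and the proof of Proposition~\ref{prop:graph}}

Put $\kappa=\eta/10$ and $\ell=\lfloor\kappa^2r/(250\lambda)\rfloor$.

\begin{claim}\label{cl:zeta}
There are $\zeta_1,\dots,\zeta_m\in\{-1,1\}^r$ such that for all $w,w'\in\{-1,1\}^r$ that differ in at most $2\ell$ coordinates,
$$
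|\{v:|\langle\zeta_v,w\rangle|\le3\kappa\sqrt r\}|\le5\kappa m\qquad\text{and}\qquad|\{v:|\langle\zeta_v,w-w'\rangle|\ge\kappa\sqrt r\}|\le r.
$$
\end{claim}
\begin{proof}
Choose the $\zeta_v$ uniformly and independently. A given $v$ lies in the first set with probability at most $4\kappa$. By Hoeffding's inequality, the first bound fails for a given $w$ with probability at most $e^{-2\kappa^2m}$. A given $v$ lies in the second set with probability at most $2e^{-\kappa^2r/(16\ell)}\le2q^{-15}$. So the second bound fails for a given pair with probability at most $(2mq^{-15})^r\le8^{-r}$. There are at most $4^r$ pairs, and $m=r^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Take $\Gamma,w,b$ from Lemma~\ref{lem:cover}, and let
$$
A(u)=\{v\in[m]:\ |\langle\zeta_v,w(u)\rangle|\le\kappa\sqrt r\}.
$$

To prove (i), let $J(u)$ be the number of coordinates in which $w(u)$ and $\zeta_v$ agree. It has the binomial distribution, and $v\in A(u)$ if and only if $|J(u)-r/2|\le\kappa\sqrt r/2$. A fraction $p_i=\binom{r-1}{i}2^{1-r}$ of the edges join the levels $J=i$ and $J=i+1$. Let $e_i$ be the mean of $|\Phi(u)-\Phi(u')|$ over these edges. The endpoints of a random such edge are uniform in their levels, so the means of $\Phi$ on the two levels differ by at most $e_i$. Let $i_0$ be the highest level on which $v$ is open. For $i\ge i_0$,
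$$
\frac{\kappa\sqrt r}{2}\Pr[J>i]\le\E\Big[\Big(J-\frac r2\Big)\mathbf 1_{\{J>i\}}\Big]=\frac r4\,p_i,
$$
where the equality follows by summing $(j-\frac r2)\binom rj=\frac r2\big(\binom{r-1}{j-1}-\binom{r-1}{j}\big)$ over $j>i$. Telescoping from level $i_0$, we find that the levels above $i_0$ contribute at most
$$
\sum_{i\ge i_0}\Pr[J>i]\,e_i\le\frac{\sqrt r}{2\kappa}\sum_ip_ie_i
$$
to $\E\Phi-\max_{u:\,v\in A(u)}\Phi(u)$. The levels below $r-i_0$ are symmetric, and the remaining levels contribute at most $0$. This proves (i).

For (ii) we use the familiar cutting of a tree into annuli. Root each component of the forest induced on $\{u:\|b(u)-b(c)\|_1\le B+1\}$. Outside the forest set $\chi_a=0$ and $\omega^a=0$. For $u$ in the forest and $a\in\{0,1\}$, let $\Delta_a(u)$ be the distance from the depth of $u$ to $a\ell+2\ell\Z$, and put
$$
\chi_a(u)=\frac{\Delta_a(u)}{\ell}\,\big(1-\|b(u)-b(c)\|_1/B\big)_+.
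$$
Since $\Delta_0+\Delta_1=\ell$, these functions have the required sum. Along an edge of the forest they change by at most $1/\ell+1/B\lesssim\lambda/r$, and they vanish at both ends of every other edge.

Let $o=o_a(u)$ be the nearest ancestor of $u$, possibly $u$ itself, with $\Delta_a(o)=0$. If there is none, let $o$ be the root. Then $w(o)$ and $w(u)$ differ in at most $2\ell$ coordinates. Define
$$
\omega^a_v(u)=\mathbf 1_{\{|\langle\zeta_v,w(o)\rangle|>3\kappa\sqrt r\}}\cdot\min\Big\{1,\Big(\frac{|\langle\zeta_v,w(u)\rangle|}{\kappa\sqrt r}-1\Big)_+\Big\}.
$$
Property (a) is clear. By Claim~\ref{cl:zeta}, the first factor vanishes for at most $5\kappa m$ blocks, and among the other blocks the second factor differs from $1$ for at most $r$. This gives (b). Finally, suppose that $\chi_a$ is positive at both ends of an edge $uu'$. One end is the parent of the other, and $\Delta_a>0$ at the child, so $o_a(u)=o_a(u')$. Hence $\omega^a(u)$ and $\omega^a(u')$ differ in at most $2r$ coordinates, in each by at most $2/(\kappa\sqrt r)$. This completes (c).
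\end{proof}

\section{The lower bound: lamps and integration by parts}\label{sec:main}

Theorem~\ref{thm:main} will follow from this statement.

\begin{theorem}\label{thm:q}
There is a normed space $X$ with $\dim X\lesssim q^{31}\log q$ and $\ee(X)\gtrsim q^{16}/(\log q)^2$.
\end{theorem}

Indeed, $\ee(X)\ge1$ always, and $\ee(X)$ does not decrease when a direct summand is added. So for a prescribed large dimension it suffices to take the largest $q$ that fits, and to note that $2+16/31<3$.

Besides the parameters of Section~\ref{sec:graph}, we use
$$
n=q^{31},\qquad k=q^{19},\qquad\rho=q^{16},\qquad\sigma=q^{13},\qquad D=q^{11},\qquad L=q^{17}.
$$
They satisfy
\begin{equation}\label{eq:par}
n=mk,\qquad\rho^2=qn=\sigma B,\qquad\sigma\sqrt r=n/\rho,\qquad L=\sigma r=D\sqrt m=q\rho.
\end{equation}

\subsection{The space and the subset}

Write $z\in\R^n$ as $(z_v)_{v\in[m]}$ with $z_v\in\R^k$. The letter $v$ will always index blocks, while $i$ and $j$ index single coordinates. Let $U$ be the tensor product of the normalized $m\times m$ Walsh--Hadamard matrix with the identity of $\R^k$. It is symmetric and orthogonal. Each coordinate of $Uz$ involves exactly one coordinate from each block, with coefficient $\pm1/\sqrt m$.

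\medskip\noindent{\bf The random point.} Put $\alpha=1/20$. Let $u\in V$ and $z\in\{-1,1\}^n$ be uniform and let $\gamma\in\R^n$ be standard Gaussian, all independent. Set
$$
\xi=\alpha Uz+\gamma.
$$
Given $\xi$, the law of $z$ is proportional to $e^{\alpha\langle U\xi,z\rangle}$. Its coordinates are therefore conditionally independent, with means $\bar z_i=\tanh(\alpha(U\xi)_i)$. Call a pair $(z,\xi)$ \emph{typical} if, with $\gamma=\xi-\alpha Uz$,
$$
\|\xi\|_\infty,\|\gamma\|_\infty\le\lambda,\qquad\|\xi\|_2,\|\gamma\|_2\le2\sqrt n,\qquad\langle Uz,\xi\rangle\ge\alpha n/2.
$$
By Gaussian and Hoeffding tail bounds, the random pair is atypical with probability $e^{-\Omega(\lambda^2)}$. This decays faster than any power of $q$.

For each $z$ and each cube of the grid $\frac1n\Z^n$, select one typical pair $(z,\xi)$ with $\xi$ in the cube, if there is one. Let $\mathcal N$ be the set of selected pairs. Since $\log|V\times\mathcal N|\lesssim n\lambda$, there is an injection $\iota:V\times\mathcal N\to\{0,1\}^{n'}$ with $n'\lesssim n\lambda$.

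\medskip\noindent{\bf The torus.} Choose greedily a coloring $\tau$ of $\{-1,1\}^k$ with at most $(k+1)^D$ colors, in which distinct points of the same color differ in more than $D$ coordinates. For $u\in V$ and $z\in\{-1,1\}^n$ let
$$
\pi(u,z)=\big(u,(\tau(z_v))_{v\notin A(u)}\big).
$$
Let $H$ be the graph on the values of $\pi$ in which $\pi(u,z)$ is joined to $\pi(u',z)$ for every $uu'\in E$ and every $z$. Then $\log|V(H)|\lesssim(B+mD)\lambda\lesssim q^{23}\lambda$. Theorem~\ref{thm:torus} with $T=r$ gives a normed space $Y=(\R^N,\|\cdot\|)$ with $N\lesssim q^{31}\lambda$, and a map $\f:V(H)\to Y/2\Z^N$.

\medskip\noindent{\bf The space.} Let $X$ be the $\ell_1$-sum of $\ell_1^n$, $\ell_1^n$, $\ell_1^M$, $Y$ and $\ell_\infty^{n'}$, so that $\dim X\lesssim q^{31}\lambda$. Let $\Lambda=2\sigma\Z^N$, placed in the summand $Y$. Define
$$
x(u,z,\xi)=\big(z,\ q\xi,\ \sigma b(u),\ \sigma\f(\pi(u,z)),\ 0\big)\in X/\Lambda.
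$$
We will move this point in three ways.
\begin{itemize}
\item Flipping one coordinate of $z_v$, where $v\in A(u)$, moves it by $2$.
\item Replacing $u$ by a neighbor moves it by at most $2\sigma$.
\item Changing one coordinate of $\xi$ by $t$ moves it by $q|t|$.
\end{itemize}
Let $S$ consist of the points $x(u',z',\xi')$, for $u'\in V$ and $(z',\xi')\in\mathcal N$, with the last component replaced by $\rho\,\iota(u',z',\xi')$. We identify $s\in S$ with its triple $(u',z',\xi')$. The set $S$ is $\rho$-separated. Attaching a separated copy of a space at a fixed distance from it is a standard device; compare \cite{JLS86,CKR04,NR17}.

The only use of the torus is the following source of Lipschitz functions.

\begin{lemma}\label{lem:lip}
Suppose that $h:V\times\{-1,1\}^n\to[-1,1]$ has three properties: $h(u,z)$ does not depend on $z_v$ when $v\in A(u)$; replacing $u$ by a neighbor changes $h$ by at most $1/r$; and changing a single block of $z$ changes $h$ by at most $1/\sqrt m$. Then the function $(u',z',\xi')\mapsto h(u',z')$ is $(4/L)$-Lipschitz on $S$.
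\end{lemma}
\begin{proof}
Let $(u,z,\xi)$ and $(u',z',\xi')$ be points of $S$ at distance $\Delta$. We may assume that $\Delta<L/2=\sigma r/2$. By Theorem~\ref{thm:torus}, $\pi(u,z)$ and $\pi(u',z')$ are then joined in $H$ by a path of length at most $2\Delta/\sigma$. It projects to a walk from $u$ to $u'$ in $\Gamma$. Follow this walk, starting with the lamps $z$, and replace $z_v$ by $z'_v$ as soon as $v$ is open. The replacements do not change $h$. We arrive with lamps $z''$ such that $|h(u,z)-h(u',z'')|\le2\Delta/(\sigma r)$.

If $z''_v\ne z'_v$, then $v$ was never open, so its color is constant along the path in $H$. Thus $z''_v=z_v$ and $\tau(z_v)=\tau(z'_v)$, which forces $\|z_v-z'_v\|_1>D$. There are at most $\Delta/D$ such blocks. Hence $|h(u',z'')-h(u',z')|\le\Delta/(D\sqrt m)$, and the lemma follows from \eqref{eq:par}.
\end{proof}

\subsection{Test functions and the proof of Theorem~\ref{thm:q}}

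Let $K=2\ee(X)$. We may assume that $K\le\rho$. Take the functionals $\mu_x$ of Lemma~\ref{lem:average}, and write $\|\mu_x\|$ for the norm dual to the supremum norm on $\R^S$. Since $S$ is $\rho$-separated,
\begin{equation}\label{eq:sep}
\|g\|_\Lip\le2\|g\|_\infty/\rho\qquad(g\in\R^S).
\end{equation}
With \eqref{eq:mu} this gives $\|\mu_x\|\le1+2K\dist(x,S)/\rho$.

From now on $x=x(u,z,\xi)$ is the random point. If $(z,\xi)$ is typical, then $x$ is within $2\rho$ of a point $s(x)=(u,z,\xi')\in S$ with $\|\xi-\xi'\|_1\le1$, and so $\|\mu_x\|\le5K$. In every case $\dist(x,S)\le q^{O(1)}(1+\|\gamma\|_2)$. Here we use that the norm constructed on $Y$ is at most the $\ell_1$ norm, so that $Y/2\Z^N$ has diameter at most $N$. By Cauchy--Schwarz,
\begin{equation}\label{eq:mass}
\E\|\mu_x\|\lesssim K\qquad\text{and}\qquad\E\big[(1+\|\gamma\|_2)\|\mu_x\|\,\mathbf 1_{\{\text{atypical}\}}\big]\le q^{-100}.
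\end{equation}

We now define functions of $s=(u',z',\xi')\in S$, which depend on $(u,z,\xi)$ as parameters. Their Lipschitz and supremum norms always refer to the variable $s$. With $\e=\alpha^2/200$, let
$$
\beta_1=\Big(1-\frac{\lambda\|\xi-\xi'\|_1}{\e n}\Big)_+,\qquad\beta_2=\Big(1-\frac{\|b(u)-b(u')\|_1}{B}\Big)_+,\qquad\beta=\beta_1\beta_2.
$$
By \eqref{eq:par}, all three have Lipschitz constant $O(\lambda/\rho^2)$, which is $O(1/n)$. For a typical pair, $\beta(s(x))\ge1-\lambda/(\e n)$. So \eqref{eq:mu} and \eqref{eq:mass} give
\begin{equation}\label{eq:lower}
\E\,\mu_x(\beta)\ge\tfrac12-O(K\lambda/\rho).
\end{equation}
Next we measure how much $z'$ copies $z$. Put
$$
O_v=\frac{\langle z_v-\bar z_v,z'_v\rangle}{k},\qquad a_v=\Big(O_v-\frac1{20}\Big)_+,\qquad\bar a=\frac1m\sum_va_v,\qquad g_v=\frac{a_v}{\max\{\bar a,1/20\}},
$$
and $g=\frac1m\sum_vg_v=\min\{1,20\bar a\}$. None of these depends on $u$, and $|O_v|\le2$. For two points of $S$ at distance $\Delta$, the mean over $v$ of the absolute change in $O_v$ is at most $2\Delta/n$. Hence, for any signs $\e_v$,
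\begin{equation}\label{eq:G}
G=\frac1m\sum_v\e_vg_v\qquad\text{satisfies}\qquad\|G\|_\infty\le1,\quad\|G\|_\Lip\lesssim1/n.
\end{equation}

The two alternatives described in the introduction correspond to the next two lemmas.

\begin{lemma}\label{lem:A}
$\E\,\mu_x(\beta g)\lesssim K/\rho$.
\end{lemma}

\begin{lemma}\label{lem:B}
$\E\,\mu_x(\beta(1-g))\lesssim K\lambda^2/\rho$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:q}]
Add the two estimates and compare with \eqref{eq:lower}. We get $1\lesssim K\lambda^2/\rho$, that is, $\ee(X)\gtrsim q^{16}/\lambda^2$.
\end{proof}

Each lemma is proved by an integration by parts, the first in $z$ and the second in $\gamma$.

\begin{proof}[Proof of Lemma~\ref{lem:A}]
For $u\in V$ let $\Phi_v(u)=\E_{z,\xi}\,\mu_x(\beta g_v)$. The quantity to be bounded is $\frac1m\sum_v\E_u\Phi_v(u)$.

Suppose first that $v\in A(u)$. Let $\psi=\beta g_v/\max\{O_v,1/20\}$. Then $\|\psi\|_\infty\lesssim1$, and $\beta g_v=O_v\psi$ because $g_v$ vanishes when $O_v\le1/20$. Thus, with $i$ ranging over the coordinates of block $v$,
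$$
\Phi_v(u)=\frac1k\sum_i\E\big[(z_i-\bar z_i)W_i\big],\qquad\text{where }W_i=\mu_x(z'_i\psi).
$$
Let a tilde denote the result of flipping $z_i$ while $u$ and $\xi$ stay fixed. Given $\xi$ and the other coordinates of $z$, the mean of $(z_i-\bar z_i)W_i$ has absolute value $\frac12(1-\bar z_i^2)|W_i-\widetilde W_i|$. The flip changes $O_v$ by $2/k$, and changes neither $\beta$ nor the other overlaps. So $\|\psi-\widetilde\psi\|_\infty\lesssim1/k$. Since $v$ is open, $\dist(x,\widetilde x)=2$. By \eqref{eq:mu} and \eqref{eq:sep},
$$
|W_i-\widetilde W_i|\le\big|\mu_x\big(z'_i(\psi-\widetilde\psi)\big)\big|+\big|(\mu_x-\mu_{\widetilde x})(z'_i\widetilde\psi)\big|\lesssim\frac{\|\mu_x\|}{k}+\frac K\rho.
$$
The bounds \eqref{eq:mass} hold for each fixed $u$, and $k\ge\rho$. Therefore
\begin{equation}\label{eq:open}
|\Phi_v(u)|\lesssim K/\rho\qquad\text{whenever }v\in A(u).
\end{equation}

Now let $u\widehat u$ be any edge, and let a hat denote the result of replacing $u$ by $\widehat u$. Let $\e_v$ be the sign of $\Phi_v(u)-\Phi_v(\widehat u)$, and let $G$ be as in \eqref{eq:G}. We have $\|\beta-\widehat\beta\|_\infty\le1/B$, $\|\widehat\beta G\|_\Lip\lesssim1/n$ and $\dist(x,\widehat x)\le2\sigma$. Hence
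\begin{equation}\label{eq:edge}
\frac1m\sum_v|\Phi_v(u)-\Phi_v(\widehat u)|=\E_{z,\xi}\Big[\mu_x\big((\beta-\widehat\beta)G\big)+(\mu_x-\mu_{\widehat x})(\widehat\beta G)\Big]\lesssim\frac KB+\frac{K\sigma}{n}.
\end{equation}
Apply Proposition~\ref{prop:graph}(i) to each $\Phi_v$ and average over $v$. By \eqref{eq:open}, \eqref{eq:edge} and \eqref{eq:par},
\[
\E\,\mu_x(\beta g)\lesssim\frac K\rho+\frac{K\sqrt r}{B}+\frac{K\sigma\sqrt r}{n}\lesssim\frac K\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
Fix $u$, and apply Proposition~\ref{prop:graph}(ii) with $c=u$, so that $\beta_2=\chi_0(u')+\chi_1(u')$. Put $R=\beta_1(1-g)$. Then $0\le R\le1$ and $\|R\|_\Lip\lesssim1/n$. It suffices to bound $\E\,\mu_x(\chi(u')R)$ for each of the two pairs $(\chi,\omega)$.

For $u'\in V$ and $z'\in\{-1,1\}^n$, let $y=(\omega_v(u')z'_v)_{v\in[m]}$. Let $f=f(u',z')\in\R^n$ be obtained from $Uy$ by moving each coordinate to the nearest point of $[-1000\lambda,1000\lambda]$. For $j\in[n]$ define
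$$
P=\max\Big\{\frac{\langle f,\gamma\rangle}{n},\frac1{200}\Big\},\qquad h_j=\frac{\chi(u')f_j}{P},\qquad F_j=Rh_j.
$$
In all cases $|h_j|,|F_j|\lesssim\lambda$.

\begin{claim}\label{cl:identity}
If $(z,\xi)$ is typical, then $\chi(u')R=\frac1n\sum_j\gamma_jF_j$ everywhere on $S$.
\end{claim}
\begin{proof}
We must show that $\langle f,\gamma\rangle\ge n/200$ at every $s\in S$ with $\chi(u')R>0$. Both $(z,\xi)$ and $(z',\xi')$ are typical, and $\beta_1>0$, so $\|\xi-\xi'\|_2^2\le2\lambda\|\xi-\xi'\|_1\le2\e n$. Thus
$$
\langle Uz',\xi\rangle\ge\frac{\alpha n}2-\sqrt{2\e}\,n=\frac{2\alpha n}{5}.
$$
Since $g<1$ we have $\bar a<1/20$, and so $\langle z-\bar z,z'\rangle\le n/10$. Also $\|\bar z\|_1\le\alpha\sqrt n\|\xi\|_2\le n/10$. Consequently
$$
\langle Uz',\gamma\rangle=\langle Uz',\xi\rangle-\alpha\langle z',z\rangle\ge\frac{\alpha n}{5}=\frac n{100}.
$$
By property (b), $\|z'-y\|_2^2\le\eta n$. Replacing $z'$ by $y$ therefore loses at most $2\sqrt\eta\,n=n/500$. Finally, $\|Uy-f\|_1\le\|Uy\|_2^2/(1000\lambda)\le n/(1000\lambda)$, so replacing $Uy$ by $f$ loses at most $n/1000$.
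\end{proof}

\begin{claim}\label{cl:Flip}
If $(z,\xi)$ is typical, then $\|F_j\|_\Lip\lesssim\lambda^2/L$.
\end{claim}
\begin{proof}
We have $\|\gamma\|_1\le2n$. So if $f$ changes by at most $\delta$ in each coordinate, then $P$ changes by at most $2\delta$, and $f_j/P$ changes by $O(\lambda\delta)$. By property (a), $h_j$ does not depend on the open blocks of $z'$. Changing any one block gives $\delta\le2/\sqrt m$. Now move $u'$ along an edge, and use property (c). If $\chi$ vanishes at one end, then $|h_j|\lesssim\lambda^2/r$ at both ends. Otherwise $\delta\lesssim\sqrt r/\sqrt m=1/r$, while $\chi$ changes by $O(\lambda/r)$, so again $h_j$ changes by $O(\lambda^2/r)$.

Thus Lemma~\ref{lem:lip} applies to $h_j/(C\lambda^2)$ for a universal $C$. It follows that $\|F_j\|_\Lip\lesssim\lambda^2/L+\lambda/n\lesssim\lambda^2/L$.
\end{proof}

Let $\partial_j$ denote differentiation in $\gamma_j$ with $u$ and $z$ fixed, so that $\partial_j\xi$ is the $j$th basis vector. The maps $\gamma\mapsto\mu_x$ and $\gamma\mapsto F_j$ are Lipschitz with values in finite-dimensional spaces, and the second is bounded. Gaussian integration by parts therefore gives
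\begin{equation}\label{eq:parts}
\E\big[\gamma_j\,\mu_x(F_j)\big]=\E\big[(\partial_j\mu_x)(F_j)\big]+\E\big[\mu_x(\partial_jF_j)\big].
\end{equation}
By \eqref{eq:mu}, $|(\partial_j\mu_x)(F_j)|\le Kq\|F_j\|_\Lip$. We use Claim~\ref{cl:Flip} for typical pairs and \eqref{eq:sep} for the others. The first term of \eqref{eq:parts} is then $O(Kq\lambda^2/L)=O(K\lambda^2/\rho)$.

For the second term, almost everywhere
$$
|\partial_j\beta_1|\lesssim\frac\lambda n,\qquad|\partial_jP|\lesssim\frac\lambda n,\qquad|\partial_jg|\le\frac{20}{n}\sum_i|\partial_j\bar z_i|\le\frac{20\alpha}{n}\sum_i|U_{ij}|=\frac{\sqrt m}{n}.
$$
Neither $\chi$ nor $f$ depends on $\gamma$. Hence $\|\partial_jF_j\|_\infty\lesssim\lambda\sqrt m/n\le1/\rho$, and by \eqref{eq:mass} the second term is $O(K/\rho)$.

Average \eqref{eq:parts} over $j$. By Claim~\ref{cl:identity} and \eqref{eq:mass}, the resulting left side differs from $\E\,\mu_x(\chi(u')R)$ by $O(\lambda q^{-100})$. This proves Lemma~\ref{lem:B}.
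\end{proof}

\end{document}
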